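\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Ll}{\mathcal{L}}

\begin{document}

\title{The largest constant below which separable $\Ll_{1,\lambda}$-spaces are isomorphic to $L_1(\mu)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a separable infinite-dimensional Banach space whose dual is $\lambda$-injective for some $\lambda<2$ is isomorphic to $\ell_1$ or to $L_1[0,1]$. This covers $\Ll_{1,\lambda}$-spaces and ranges of projections of norm less than $2$ on $L_1[0,1]$. For injective duals and for $\Ll_{1,\lambda}$-spaces the constant $2$ cannot be increased.
\end{abstract}

\section{Introduction.}

Let $X$ be a real or complex Banach space, regarded as a subspace of $X^{**}$, and let $\lambda\ge1$. It is called an $\Ll_{1,\lambda}$-space if each of its finite-dimensional subspaces lies in a finite-dimensional subspace $E$ with $d(E,\ell_1^{\dim E})\le\lambda$. A Banach space is $\lambda$-injective if it is the range of a projection of norm at most $\lambda$ in every Banach space containing it. We write $L_1$ for $L_1[0,1]$.

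In this note we determine how large $\lambda$ may be if every separable $\Ll_{1,\lambda}$-space, or every separable space with $\lambda$-injective dual, is to be isomorphic to an $L_1(\mu)$-space. In both cases the threshold is $2$.

The isometric case is classical (see \cite{Gro} and \cite{LP}). Zippin \cite{Zip75} proved that an $\Ll_{1,\lambda}$-subspace of $\ell_1$ is isomorphic to $\ell_1$ if $\lambda$ is close enough to $1$. For such $\lambda$, Alspach and Johnson \cite{AJ} showed that $\Ll_{1,\lambda}$-subspaces of $L_1$ are complemented. Whether an $\Ll_{p,\lambda}$-subspace of $L_p$ with $\lambda$ close to $1$ must be isomorphic to some $L_p(\mu)$ was left open by Alspach \cite{Als}; we answer this for $p=1$. The finite-dimensional problem near $\lambda=1$ was solved by Zippin \cite{Zip81}, and Der\c{e}gowska and Lewandowska \cite{DL} have obtained a linear estimate for $\lambda<22/21$.

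A related question of Lindenstrauss and Rosenthal \cite{LR} asks whether every infinite-dimensional complemented subspace of $L_1$ is isomorphic to $\ell_1$ or $L_1$. This is so if the subspace has the Radon--Nikod\'ym property \cite{LS} or contains a copy of $L_1$ \cite{ES}. Recently Acuaviva \cite{Acu} found counterexamples, with projections of norm at most $4+3\sqrt2$. We show that no counterexample has a projection of norm less than $2$. We know of no earlier result of this kind with a constant greater than $1$.

Thus the infimum of the norms of projections that give counterexamples lies between $2$ and $4+3\sqrt2$. Its exact value is not determined here.

\section{Main result.}

\begin{theorem}\label{main}
Let $X$ be a separable infinite-dimensional Banach space and let $1\le\lambda<2$. Then $X$ is isomorphic to $\ell_1$ or to $L_1$ under any one of the following conditions:
\begin{enumerate}
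\item[(i)] $X^*$ is $\lambda$-injective;
\item[(ii)] $X$ is an $\Ll_{1,\lambda}$-space;
\item[(iii)] $X$ is the range of a projection of norm at most $\lambda$ on some $L_1(\mu)$.
\end{enumerate}
On the other hand, there is a separable space which has a $2$-injective dual, is an $\Ll_{1,2+\varepsilon}$-space for every $\varepsilon>0$, and is not isomorphic to any $L_1(\mu)$.
\end{theorem}

The space in the last sentence is Lindenstrauss' subspace of $\ell_1$ \cite{Lin}. The positive part rests on two propositions. In both, an operator of norm less than $2$ is split into two pieces whose norms add, so that if one piece acts as the identity, the other is a strict contraction.

Recall that $Y$ is $L$-embedded if $Y^{**}=Y\oplus_1Y_s$ for some subspace $Y_s$. Every $L_1(\mu)$ is $L$-embedded \cite[Chapter IV]{HWW}.

\begin{proposition}\label{local}
Let $X$ be a closed subspace of an $L$-embedded space $Y$, and let $1\le\lambda<2$. Suppose that $R:Y\to Y^{**}$ is an operator such that $\|R\|\le\lambda$, $R(Y)\subset X^{\perp\perp}$ and $Rx=x$ for $x\in X$. Then there is a projection of $Y$ onto $X$ of norm at most $\lambda$.
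\end{proposition}

\begin{proposition}\label{dich}
Let $P$ be a projection on $L_1$ with $\|P\|<2$. Then either $P$ factors through $\ell_1$, or the identity of $L_1$ factors through $P$.
\end{proposition}

\emph{Proof of Proposition \ref{local}.} Write $R=A+B$ with $A:Y\to Y$ and $B:Y\to Y_s$. The operator $(A,B):Y\to Y\oplus_1Y_s$ has norm at most $\lambda$, and so does its second adjoint. Hence
\begin{equation}\label{AB}
\|A^{**}\eta\|+\|B^{**}\eta\|\le\lambda\|\eta\|,\qquad \eta\in Y^{**}.
\end{equation}
On $X$ we have $A=Id$ and $B=0$. By weak$^*$ continuity, $A^{**}=Id$ and $B^{**}=0$ on $X^{\perp\perp}$.

Fix $y\in Y$ and take $\eta=By=Ry-Ay$. Since $Ry\in X^{\perp\perp}$,
\[
A^{**}\eta=Ry-A^2y=(Ay-A^2y)+By,\qquad \|B^{**}\eta\|=\|BAy\|.
\]
Here $Ay-A^2y\in Y$ and $By\in Y_s$, so (\ref{AB}) gives
\[
\|Ay-A^2y\|+\|BAy\|\le(\lambda-1)\|By\|.
\]
Apply this to $A^ky$ and put $b_k=\|BA^ky\|$. We get $b_{k+1}\le(\lambda-1)b_k$, so $b_k\to0$. We also get $\|A^{k+1}y-A^{k+2}y\|\le b_k-b_{k+1}$. Therefore $Py=\lim_kA^ky$ exists, and
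\[
\|Py\|\le\|Ay\|+b_0=\|Ry\|\le\lambda\|y\|.
\]
Since $b_k\to0$, we have $Py=\lim_kRA^ky\in X^{\perp\perp}\cap Y=X$. Clearly $P$ fixes $X$. $\Box$

\bigskip
\emph{Proof of Proposition \ref{dich}.} We may assume that $P\ne0$. Put $\lambda=\|P\|$ and let $X$ be the range of $P$.

Let $\Delta=\{0,1\}^{\mathbb N}$. Denote by $\D_n$ the partition of $\Delta$ into cylinders determined by the first $n$ coordinates, and by $I_n(s)$ the member of $\D_n$ containing $s$. We identify $L_1$ with $L_1(\mu)$, where $\mu$ is a nonatomic Borel probability on $\Delta$ that is positive on all cylinders.

We use the representation of operators by measures (cf.\ \cite{Kal}). There is a finite scalar measure $\pi$ on $\Delta\times\Delta$, the \emph{kernel} of $P$, such that
\[
\int g\,Pf\,d\mu=\int f(t)g(u)\,d\pi(t,u),\qquad f\in L_1(\mu),\ g\in L_\infty(\mu).
\]
The first marginal of $\Gamma=|\pi|$ is at most $\lambda\mu$, and the second is absolutely continuous with respect to $\mu$. Indeed, set $\pi(I\times J)=\int_JP\chi_I\,d\mu$ for cylinders $I,J$. The function $h_0=\sup_n\sum_{I\in\D_n}|P\chi_I|$ is integrable by monotone convergence. Hence $\pi$ extends to a measure with $|\pi|(I\times\Delta)\le\lambda\mu(I)$ and $|\pi|(\Delta\times J)\le\int_Jh_0\,d\mu$.

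Let $K$ be the positive operator with kernel $\Gamma$, so that $\|K\|\le\lambda$. For a bounded Borel function $\varphi$ on $\Delta\times\Delta$, let $P[\varphi]$ and $K[\varphi]$ be the operators with kernels $\varphi\pi$ and $\varphi\Gamma$. Then $|P[\varphi]f|\le K[|\varphi|]\,|f|$.

We make a change of density. Let $g_0$ be the multiple of $\sum_{k\ge0}4^{-k}K^k1$ with integral one. Then $g_0>0$ and $Kg_0\le4g_0$. The isometry $f\mapsto f/g_0$ of $L_1(\mu)$ onto $L_1(g_0\mu)$ carries $P$ to the operator with kernel $g_0(t)\pi$. The second marginal of $g_0(t)\Gamma$ is $(Kg_0)\mu\le4g_0\mu$. Replacing $\mu$ by $g_0\mu$, we may therefore assume that
\[
K1\le4 .
\]
Finally, fix $q>1$ so large that $\lambda'=24^{1/q}\lambda<2$, and put
\[
p=\frac q{q-1},\qquad \theta=\frac1{2q}.
\]

The first lemma is the only place in this proof where the constant $2$ is essential.

\begin{lemma}\label{weight}
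Let $\omega$ be a positive Borel function, bounded and bounded away from zero, with $K\omega\le8\omega$. Put $N_\omega(f)=\left(\int|f|^p\omega^{1-p}d\mu\right)^{1/p}$. Then for every $x\in X\cap L_p(\mu)$ there is $y\in L_p(\mu)$ such that
\[
Py=x,\qquad y=\omega^\theta P(\omega^{-\theta}y),\qquad N_\omega(y)\le\frac{N_\omega(x)}{2-\lambda'}.
\]
\end{lemma}

\emph{Proof.} Write $N=N_\omega$. For $0\le z\le\theta$ put $w_z(t,u)=(\omega(u)/\omega(t))^z$ and
\[
P_zf=\omega^zP(\omega^{-z}f)=P[w_z]f.
\]
Let $M(t,u)=\max\{1,\omega(u)/\omega(t)\}$. Since
\[
w_z+|1-w_z|\le\max\{1,w_z^2\}\le M^{1/q},
\]
we have
\begin{equation}\label{point}
|P_zf|+|(P-P_z)f|\le K[M^{1/q}]\,|f| .
\end{equation}
We estimate the right side by Schur's test. Note that $\omega(t)M(t,u)\le\omega(t)+\omega(u)$ and $K\omega+\omega K1\le12\omega$. So for $f\in L_p(\mu)$ and bounded $g\ge0$, H\"older's inequality gives
\begin{align*}
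\int g\,K[M^{1/q}]|f|\,d\mu
&\le\left(\int|f(t)|^p\omega(t)^{1-p}\,d\Gamma\right)^{1/p}
\left(\int g(u)^q\,\omega(t)M(t,u)\,d\Gamma\right)^{1/q}\\
&\le\lambda^{1/p}N(f)\left(12\int g^q\omega\,d\mu\right)^{1/q}.
\end{align*}
The norm dual to $N$ is $(\int|g|^q\omega\,d\mu)^{1/q}$. Hence $N(K[M^{1/q}]|f|)\le12^{1/q}\lambda N(f)$. Combining this with (\ref{point}) and the inequality $N(a)+N(b)\le2^{1/q}N(|a|+|b|)$, we obtain
\begin{equation}\label{split}
N(P_zf)+N((P-P_z)f)\le\lambda'N(f).
\end{equation}
In particular, $P$ is bounded on $L_p(\mu)$, where its range is the closed subspace $X_p=X\cap L_p(\mu)$.

Let $v\in X_p$ and $y=\omega^zv$. Then $P_zy=y$, so (\ref{split}) gives $N(Py-y)\le(\lambda'-1)N(y)$. Thus
\begin{equation}\label{below}
N(Py)\ge(2-\lambda')N(y).
\end{equation}
Consider the operators $T_zv=P(\omega^zv)$ on $X_p$, for $0\le z\le\theta$. They depend continuously on $z$ in the operator norm, and $T_0=Id$. By (\ref{below}) they are bounded below uniformly in $z$. Hence the set of $z$ for which $T_z$ is invertible is both open and closed in $[0,\theta]$, and so $T_\theta$ is invertible. The function $y=\omega^\theta T_\theta^{-1}x$ has the required properties. $\Box$

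\bigskip
We produce the weights by Rubio de Francia's iteration. Let $G=\sum_{k\ge0}8^{-k}K^k$, so that $\|G\|\le2$, $G1\le2$ and $KG\le8G$. For a clopen set $E\subset\Delta$ put $\omega_E=G\chi_E+\mu(E)$. Then $\omega_E$ is additive in $E$, and
\begin{equation}\label{omega}
\chi_E+\mu(E)\le\omega_E\le3,\quad K\omega_E\le8\omega_E,\quad |P\chi_E|\le8\omega_E,\quad \int\omega_E\,d\mu\le3\mu(E).
\end{equation}
There are only countably many clopen sets. So we can choose Borel versions of these functions for which additivity and the first pair of inequalities hold everywhere. For each $t$, the set function $E\mapsto\omega_E(t)$ then extends to a Borel measure $\rho_t$. It satisfies $\rho_t\ge\delta_t$ and $\|\rho_t\|\le3$. Moreover, for all Borel sets $E$,
\begin{equation}\label{mean}
\int\rho_t(E)\,d\mu(t)\le3\mu(E).
\end{equation}
Consider the Borel set
\[
Z=\left\{(s,t):\ \rho_t(I_n(s))/\mu(I_n(s))\to\infty\right\},
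\]
and let $\sigma_t$ be the restriction of $\rho_t$ to $\{s:(s,t)\in Z\}$. By the martingale convergence theorem, $\sigma_t$ is the $\mu$-singular part of $\rho_t$. In particular $\sigma_t\ge\delta_t$, so $\sigma_t\neq0$.

The two alternatives of the proposition correspond to whether or not these measures overlap.

\begin{lemma}\label{sing}
If $\sigma_t\perp\sigma_u$ for $\Gamma$-almost all $(t,u)$, then $P$ factors through $\ell_1$.
\end{lemma}

\emph{Proof.} For each cylinder $I$, apply Lemma \ref{weight} with $\omega=\omega_I$ and $x=P\chi_I$, and call the resulting function $y_I$. Put $C=8/(2-\lambda')$. By (\ref{omega}),
\begin{equation}\label{bound}
\sum_{I\in\D_n}\int|y_I|^p\omega_I^{1-p}\,d\mu\le C^p\sum_{I\in\D_n}\int\omega_I\,d\mu\le3C^p .
\end{equation}
Define a finite measure $\nu$ and functions $f_n$ on $\Delta\times\Delta$ by
\[
d\nu(s,t)=d\rho_t(s)\,d\mu(t),\qquad f_n(s,t)=\frac{y_I(t)}{\rho_t(I)}\quad(s\in I\in\D_n).
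\]
The left side of (\ref{bound}) equals $\int|f_n|^pd\nu$. So a subsequence of $(f_n)$ converges weakly in $L_p(\nu)$ to some $f$.

For clopen $E$, the formula $(U_Eg)(t)=\int_Eg(s,t)\,d\rho_t(s)$ defines a bounded operator $U_E:L_p(\nu)\to L_1(\mu)$. For large $n$, the function $U_Ef_n$ is the sum of the $y_I$ with $I\in\D_n$, $I\subset E$. Thus $PU_Ef_n=P\chi_E$, and in the limit
\begin{equation}\label{lift}
PU_Ef=P\chi_E .
\end{equation}

We claim that $f=0$ almost everywhere on $Z$. We use the identity $y_I=\omega_I^\theta P(\omega_I^{-\theta}y_I)$, then the inequality $\sigma_u\le\rho_u$, and then H\"older's inequality with (\ref{bound}):
\begin{align*}
\int_Z|f_n|\,d\nu
&=\sum_{I\in\D_n}\int|y_I(u)|\,\frac{\sigma_u(I)}{\rho_u(I)}\,d\mu(u)\\
&\le\sum_{I\in\D_n}\int|y_I(t)|\left(\frac{\rho_u(I)}{\rho_t(I)}\right)^{\theta}\frac{\sigma_u(I)}{\rho_u(I)}\,d\Gamma(t,u)\\
&\le\sum_{I\in\D_n}\int|y_I(t)|\left(\frac{\sigma_u(I)}{\rho_t(I)}\right)^{\theta}d\Gamma(t,u)\\
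&\le(3\lambda C^p)^{1/p}\left(\int\sum_{I\in\D_n}\sqrt{\rho_t(I)\sigma_u(I)}\;d\Gamma(t,u)\right)^{1/q}.
\end{align*}
The last sum is at most $3$. Since $\sigma_u\perp\mu$, the hypothesis gives $\rho_t\perp\sigma_u$ for $\Gamma$-almost all $(t,u)$. For such a pair and any $\varepsilon>0$, there is a clopen $E$ with $\rho_t(E)<\varepsilon$ and $\sigma_u(\Delta\setminus E)<\varepsilon$. By the Cauchy--Schwarz inequality, the sum is then at most $2\sqrt{3\varepsilon}$ for large $n$. Dominated convergence gives $\int_Z|f_n|\,d\nu\to0$, which proves the claim.

Outside $Z$ the measure $\nu$ is absolutely continuous with respect to $\mu\otimes\mu$. So $f\,d\nu=k\,d(\mu\otimes\mu)$ for some $k\in L_1(\mu\otimes\mu)$. The function $F(s)=P(k(s,\cdot))$ is Bochner integrable, and (\ref{lift}) says that
\[
P\chi_E=\int_EF\,d\mu
\]
for clopen $E$, hence for all Borel $E$. It follows that $\|F\|\le\lambda$ almost everywhere and that $Pg=\int gF\,d\mu$ for all $g\in L_1(\mu)$. That is, $P$ is representable. By the theorem of Lewis and Stegall \cite{LS}, a representable operator on $L_1(\mu)$ factors through $\ell_1$. $\Box$

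\bigskip
The next lemma uses correlated sampling, an idea of Broder, Kleinberg--Tardos and Holenstein for measures on a finite set (see \cite{BGH}, and \cite{AS} for the version with exponential variables). We iterate it along a sparse sequence of partitions.

\begin{lemma}\label{common}
If the hypothesis of Lemma \ref{sing} fails, then there is a Borel map $W:\Delta\to\Delta$ such that the image of $\mu$ under $W$ is nonatomic and
\[
\Gamma\{(t,u):W(t)=W(u)\}>0.
\]
\end{lemma}

\emph{Proof.} Let $a_t=\sigma_t/\|\sigma_t\|$. For a triple $(s,t,u)$ and $I=I_n(s)$ put
\[
r_n=\frac{a_u(I)}{a_t(I)},\qquad d_n=\left\|a_u(\,\cdot\,|I)-a_t(\,\cdot\,|I)\right\|
\]
if $a_t(I)a_u(I)>0$, and $r_n=0$, $d_n=2$ otherwise. The norm is the total variation. These are Borel functions on $\Delta^3$.

Fix $(t,u)$, and let $r$ be the density of the part of $a_u$ that is absolutely continuous with respect to $a_t$. By the martingale differentiation theorem, for $a_t$-almost every $s$,
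\[
r_n\to r(s),\qquad \frac{|a_u-r(s)a_t|(I_n(s))}{a_t(I_n(s))}\to0 .
\]
Consequently $d_n\to0$ for $a_t$-almost every $s$ with $r(s)>0$. The set $\{r>0\}$ has positive $a_t$-measure unless $a_t\perp a_u$.

Let $d\Theta=da_t(s)\,d\Gamma(t,u)$, and let $H$ be the set of triples for which $r_n$ has a limit $r_\infty\in(0,\infty)$. By assumption $\Theta(H)>0$. Also $d_n+|\log(r_n/r_\infty)|\to0$ almost everywhere on $H$. By the Borel--Cantelli lemma, we can choose $0=n_0<n_1<\dots$ so that these quantities are summable along $(n_k)$ almost everywhere on $H$. For $k\ge1$ put
\[
\varphi_k=\frac{\min\{1,\,r_{n_k}/r_{n_{k-1}}\}}{1+d_{n_{k-1}}},
\]
with $\varphi_k=0$ when $r_{n_k}=0$. Then $0\le\varphi_k\le1$, and $\Phi=\prod_k\varphi_k$ is positive almost everywhere on $H$. Hence $\int\Phi\,d\Theta>0$.

Attach independent standard exponential random variables $\xi_I$ to the cylinders $I$. For $t\in\Delta$ define $J_0(t)=\Delta$. Let $J_k(t)$ be the cylinder that minimizes $\xi_I/a_t(I)$ among those $I\in\D_{n_k}$ with $I\subset J_{k-1}(t)$ and $a_t(I)>0$. Ties are broken lexicographically. Let $W(t)$ be the point of $\bigcap_kJ_k(t)$. This is a jointly Borel function of $t$ and $(\xi_I)$. Given $J_{k-1}(t)=J$, the cylinder $I$ is chosen with probability $a_t(I|J)$. So for each $t$ the random point $W(t)$ has distribution $a_t$.

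Now fix $(t,u)$ and condition on $J_{k-1}(t)=J_{k-1}(u)=J$. For the members $I$ of $\D_{n_k}$ contained in $J$, write $\alpha_I=a_t(I|J)$ and $\beta_I=a_u(I|J)$. Suppose $\alpha_I\beta_I>0$. Both $t$ and $u$ choose $I$ if
\[
\xi_{I'}>\xi_I\max\{\alpha_{I'}/\alpha_I,\ \beta_{I'}/\beta_I\}\qquad\text{for all }I'\ne I.
\]
This event is independent of the earlier choices, and its probability is
\[
\left(\sum_{I'}\max\left\{\frac{\alpha_{I'}}{\alpha_I},\frac{\beta_{I'}}{\beta_I}\right\}\right)^{-1}
\ge\frac{\min\{\alpha_I,\beta_I\}}{\sum_{I'}\max\{\alpha_{I'},\beta_{I'}\}}
\ge\alpha_I\,\varphi_k(s,t,u),\qquad s\in I.
\]
Multiplying these bounds and summing over $I\in\D_{n_k}$, we get
\[
\mathbb P\{J_k(t)=J_k(u)\}\ge\int\varphi_1\cdots\varphi_k\,da_t(s).
\]
Letting $k\to\infty$ and integrating with respect to $\Gamma$, we find
\begin{equation}\label{agree}
\mathbb E\,\Gamma\{(t,u):W(t)=W(u)\}\ge\int\Phi\,d\Theta>0 .
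\end{equation}

On the other hand, each $a_t$ is carried by a $\mu$-null Borel set $N_t$. By (\ref{mean}), $a_u(N_t)=0$ for $\mu$-almost every $u$. For such $u$ we have $\mathbb P\{W(t)=W(u)\}=0$. By Fubini's theorem, almost surely
\[
(\mu\otimes\mu)\{(t,u):W(t)=W(u)\}=0,
\]
which means that the image of $\mu$ under $W$ is nonatomic. In view of (\ref{agree}), some realization of $W$ has both required properties. $\Box$

\bigskip
It remains to factor the identity of $L_1$ through $P$, given $W$ as in Lemma \ref{common}. We do this by passing to a corner on which the off-diagonal part of an operator is small. This technique is due to Kalton \cite{Kal}; a condition on corners of the same type is used by Shvidkoy \cite{Shv} in connection with the Daugavet equation.

Let $m$ be the image of $\mu$ under $W$, and let $D=\{(t,u):W(t)=W(u)\}$. Since $|\pi|(D)>0$, there are clopen sets $A,B$ with $\pi(D\cap(A\times B))\ne0$. Define contractions $U:L_1(m)\to L_1(\mu)$ and $V:L_1(\mu)\to L_1(m)$ by
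\[
U\phi=\chi_A\cdot(\phi\circ W),\qquad \int\psi\,Vf\,dm=\int_B(\psi\circ W)f\,d\mu\quad(\psi\in L_\infty(m)).
\]
The kernel $\tau$ of $S=VPU$ is the image of $\pi|_{A\times B}$ under $W\times W$. It gives nonzero mass to the diagonal of $\Delta\times\Delta$, and the first marginal of $|\tau|$ is at most $\lambda m$. Therefore
\[
S\phi=h\phi+S'\phi,
\]
where $h\in L_\infty(m)$ is nonzero and the kernel $\tau'$ of $S'$ vanishes on the diagonal.

Let $b_n$ be the $m$-density of the first marginal of $|\tau'|$ restricted to $\bigcup_{I\in\D_n}I\times I$. These unions decrease to the diagonal, so $\int b_n\,dm\to0$. Choose $\delta>0$ with $m\{|h|\ge2\delta\}>0$. Then for some $n$ and some $I\in\D_n$ the set
\[
E=I\cap\{|h|\ge2\delta\}\cap\{b_n\le\delta\}
\]
has positive measure. For $\phi$ supported on $E$,
\[
\|\chi_E\,S'\phi\|\le\int|\phi|\,b_n\,dm\le\delta\|\phi\|.
\]
Hence $\phi\mapsto\chi_E\,S\phi$ is invertible on $L_1(E,m)$. This space is isometric to $L_1$ because $m$ is nonatomic. So the identity of $L_1$ factors through $P$, and Proposition \ref{dich} is proved. $\Box$

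\bigskip
We can now assemble the two propositions.

\smallskip
\emph{Proof of Theorem \ref{main}.} Assume (iii) first. The space $X$ lies in a separable closed sublattice of $L_1(\mu)$, and this sublattice is isometric to a $1$-complemented subspace of $L_1$. So we may take $X$ to be the range of a projection $P$ on $L_1$ with $\|P\|\le\lambda$, and apply Proposition \ref{dich}.

If $P$ factors through $\ell_1$, then $X$ is isomorphic to an infinite-dimensional complemented subspace of $\ell_1$. By Pe{\l}czy\'nski's theorem \cite{Pel}, it is isomorphic to $\ell_1$. Otherwise each of $X$ and $L_1$ is isomorphic to a complemented subspace of the other. Since $L_1$ is isomorphic to $\ell_1(L_1)$, the decomposition method of \cite{Pel} shows that $X$ is isomorphic to $L_1$.

Next assume (i) or (ii). Let $Q:\ell_1\to X$ be a metric surjection, so that $Q^*:X^*\to\ell_\infty$ is an isometric embedding. There is an operator $\Lambda:\ell_\infty\to X^*$ with
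\[
\Lambda Q^*=Id,\qquad\|\Lambda\|\le\lambda .
\]
Under (i) this is immediate from the definition. Under (ii), the subspaces $E\subset X$ with $d(E,\ell_1^{\dim E})\le\lambda$ are directed by inclusion and cover $X$. Each has a linear lifting $s_E:E\to\ell_1$ with $Qs_E=Id_E$ and $\|s_E\|\le\lambda+1/\dim E$. We put $(\Lambda\phi)(x)=\lim_E\phi(s_Ex)$, the limit being taken along an ultrafilter that refines the order filter.

The space $Y=\ell_\infty^*$ is an $L_1(\mu)$-space. Let $J:X\to Y$ be the restriction of $\Lambda^*$ to $X$. Then $Q^{**}Jx=x$ for $x\in X$, so $J$ is an isomorphic embedding. The operator $R=J^{**}Q^{**}:Y\to Y^{**}$ has norm at most $\lambda$, takes values in $(JX)^{\perp\perp}$, and fixes $JX$. By Proposition \ref{local}, the space $JX$ satisfies (iii). Hence $X$ is isomorphic to $\ell_1$ or $L_1$.

Finally, we check the properties of Lindenstrauss' space. Let $\mu$ be the coin-tossing measure on $\Delta$ and let $\D=\bigcup_n\D_n$. Define a surjection $Q_0:\ell_1(\D)\to L_1(\mu)$ by $Q_0e_I=\chi_I/\mu(I)$, and put $X=\ker Q_0$.

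Let $X_n$ consist of the elements of $X$ supported on $\D_0\cup\dots\cup\D_n$. It has a basis consisting of the vectors
\[
u_I^{(n)}=e_I-\sum_{I'\in\D_n,\ I'\subset I}\frac{\mu(I')}{\mu(I)}\,e_{I'},\qquad I\in\D_{<n}=\D_0\cup\dots\cup\D_{n-1},
\]
and
\[
\sum|c_I|\le\left\|\sum c_Iu_I^{(n)}\right\|\le2\sum|c_I| .
\]
The operators $R_nx=\sum_{I\in\D_{<n}}x_Iu_I^{(n)}$ map $\ell_1(\D)$ into $X_n$ and have norm at most $2$. If $x^{(n)}$ is the restriction of $x$ to $\D_{<n}$, then $\|R_nx-x^{(n)}\|=\|Q_0x^{(n)}\|$. So $R_nx\to x$ for $x\in X$. Thus the increasing union of the $X_n$ is dense in $X$, and a small perturbation shows that $X$ is an $\Ll_{1,2+\varepsilon}$-space for every $\varepsilon>0$.

A pointwise weak$^*$ cluster point of $(R_n)$ is an operator $R:\ell_1(\D)\to X^{**}$ of norm at most $2$ that fixes $X$. Its adjoint, restricted to $X^*$, is a right inverse of the restriction map $\ell_\infty(\D)\to X^*$. Hence $X^*$ is $2$-injective.

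If $X$ were isomorphic to an $L_1(\nu)$-space, there would be a projection of $X^{**}$ onto $X$. Composing it with $R$ would give a projection of $\ell_1(\D)$ onto $X$. Then $L_1$, which is isomorphic to $\ell_1(\D)/X$, would embed into $\ell_1$, and this is impossible. The same example shows that Proposition \ref{local} fails for $\lambda=2$. $\Box$

\end{document}
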